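# Short rational equivalences on very general Jacobians and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $J$ be the Jacobian of a very general curve of genus $g\ge 3$. We prove that every effective zero-cycle rationally equivalent to $k\{0\}$ is supported on torsion points if and only if $k\le g-2$. This follows from a lower bound for the rank of a quadratic relation among homologically trivial divisors, valid in any Hodge generic family. Our tools are Mumford's two-forms and Gao's Ax–Schanuel theorem. We show that the bound is attained for Jacobians, for Prym varieties, and for abelian varieties of dimension $3$ to $6$. We also find on every abelian fourfold a non-torsion homologically trivial divisor whose cube is zero.

## Introduction

We work over $\mathbb C$, and Chow groups have rational coefficients. Let $A$ be an abelian variety of dimension $g$. By a *quadratic relation* on $A$ we mean a nonzero element in the kernel of the intersection product
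$$\operatorname{Sym}^2\operatorname{Pic}^0(A)_{\mathbb Q}\longrightarrow CH^2(A).$$
It can be written $\sum_{i=1}^r c_iD_i^2$, with $c_i\in\mathbb Q^\times$ and the $D_i$ linearly independent. The number $r$ is its *rank*, and $\rho(A)$ is the least rank that occurs. This invariant controls the *orbit* $|k\{0\}|$, the set of effective zero-cycles rationally equivalent to $k\{0\}$ in the usual integral sense: for $k\le\rho(A)$ all of them are supported on torsion points.

After Pirola's work [10], the orbits on very general abelian varieties have been studied mainly through their dimension. Voisin [15] proved that $|k\{0\}|$ is countable for $g\ge 2k-1$, and Martin [8] extended this to all orbits of degree $k$. Colombo, Naranjo and Pirola [5] bounded the number of moduli for which $|2\{0\}|$ contains a generating curve. These results do not describe the isolated points of an orbit. Recently Voisin [16] proved that $\rho(A)\ge2$ for a very general abelian variety of dimension at least $4$ and for a very general Jacobian of genus $4$, and so determined $|2\{0\}|$ in these cases. She left open the Jacobians of higher genus, as well as dimension $3$.

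We answer the question for Jacobians in every genus $g\ge3$ and every degree. The very general Jacobian has $\rho=g-2$, and non-torsion points appear in $|k\{0\}|$ exactly when $k\ge g-1$ (3.2.1). A very general abelian variety has $\rho\ge (g-1)(g-2)/2$. For $g=3,4,5,6$ the exact values are $1,3,6,10$, and a very general Prym variety of dimension $g\ge5$ has $\rho=g+1$ (4.1.1). We do not determine $\rho$ for very general abelian varieties of dimension at least $7$.

All the lower bounds come from the inequality $\rho\ge n-2g+1$ for a Hodge generic family with $n$ moduli. If two rows of the period matrix are held fixed, Mumford's argument makes certain abelian integrals move in an isotropic subspace, and the Ax–Schanuel theorem computes the dimension in which they actually move. A different theorem of Ax–Schanuel type was used in [16], through an argument of Baldi. The relations of least rank come from torsion divisors with few points in their support.

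The last section concerns cubes. Although a very general abelian fourfold has no non-torsion $D\in\operatorname{Pic}^0$ with $D^2=0$, every abelian fourfold has one with $D^3=0$.

## 1. The theorems of Mumford and Gao.

We collect here the known results on which the lower bound rests.

### 1.1. Zero-cycles and divisors

Put $A_{\mathbb Q}=A(\mathbb C)\otimes\mathbb Q=A(\mathbb C)/\text{torsion}$. A point $x\in A$ defines a divisor class $\ell_x$ on the dual $\hat A$, and this identifies $A_{\mathbb Q}$ with $\operatorname{Pic}^0(\hat A)_{\mathbb Q}$. The Fourier transform $CH(A)\to CH(\hat A)$ is bijective and sends $\{x\}$ to $\exp(\ell_x)$, see [3]. Hence
$$\sum_i n_i\{x_i\}=0\ \text{ in } CH_0(A)\quad\Longleftrightarrow\quad \sum_i n_i\ell_{x_i}^{\,j}=0\ \text{ for all } j\ge0. \tag{1}$$
Since $\rho$ is an isogeny invariant, we may regard quadratic relations as nonzero elements in the kernel of
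$$\mu:\operatorname{Sym}^2A_{\mathbb Q}\to CH^2(\hat A),\qquad xy\mapsto\ell_x\ell_y .$$
The rank of a sum of squares $\sum x_i^2$ equals the dimension of the span of the $x_i$, because it is a positive definite form on the dual of that span.

### 1.2. Two-forms in a family

We use Mumford's argument [9] in the following form.

**1.2.1. Lemma.** *Let $\pi:\mathcal A\to Y$ be an abelian scheme over a smooth variety. Let $s_i$ be sections and $n_i$ rational numbers such that $\sum n_i\{s_i(y)\}=0$ in $CH_0(A_y)$ for all $y$. There is a dense Zariski open $U\subset Y$ such that $\sum n_is_i^*\omega=0$ for every locally closed complex submanifold $\Sigma\subset U$ and every holomorphic $2$-form $\omega$ on $\mathcal A_\Sigma$.*

*Proof.* By the spreading principle [14, Chapter 3], the cycle $Z=\sum n_is_i(Y)$ vanishes in $CH^g(\mathcal A_U)$ for some $U$. Its Dolbeault class therefore vanishes. The sections are transverse to $\mathcal A_\Sigma$, so the current of integration over $Z_\Sigma$ is $\bar\partial T$, with $T$ of type $(g,g-1)$. Then $\sum n_is_i^*\omega=\bar\partial\,\pi_*(\omega\wedge T)$. The current $\pi_*(\omega\wedge T)$ has type $(2,-1)$, so it is zero. ∎

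### 1.3. Gao's theorem

Let $\mathbb A_g$ be a fine moduli space of principally polarized abelian varieties with level structure. A point is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$. Let $M\to\mathbb A_g$ be the $r$-th fibre power of the universal family. It is a mixed Shimura variety of Kuga type, with uniformization
$$u:X=\mathfrak H_g\times(\mathbb C^g)^r\longrightarrow M .$$

**Theorem** ([7, Theorem 1.1 and §3]). *Let $Z\subset X$ be an irreducible analytic germ, and let $W$ be the smallest weakly special subvariety of $M$ containing $u(Z)$. Then*
$$\dim Z^{\rm Zar}+\dim u(Z)^{\rm Zar}\ \ge\ \dim Z+\dim W. \tag{2}$$

Call a point $(A,x_1,\dots,x_r)$ of $M$ *free* if the $x_i$ are linearly independent in $A_{\mathbb Q}$. The points which are not free, or which lie over a point that is not Hodge generic, form a countable union of closed subvarieties.

**Fact.** *If a weakly special subvariety $W\subset M$ has positive dimensional image in $\mathbb A_g$ and contains a free point with $A$ Hodge generic, then $W=M$.*

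Indeed, the image of $W$ is weakly special and passes through a Hodge generic point, so it is $\mathbb A_g$ by the simplicity of $\mathrm{PGSp}_{2g}$. The universal family has no constant part. The description of weakly special subvarieties in [7, §3] then shows that $W$ is a torsion translate of an abelian subscheme. The generic endomorphism ring is $\mathbb Z$, so a proper subvariety of this kind satisfies a nontrivial equation $\sum n_ix_i=0$ and has no free point.

## 2. The lower bound.

### 2.1. Spreading out a relation

Let $g\ge2$, and let $B\subset\mathbb A_g$ be an irreducible closed subvariety of dimension $n$ which contains a Hodge generic point.

**2.1.1. Theorem.** *The very general member $A$ of $B$ satisfies $\rho(A)\ge n-2g+1$.*

The proof is given in 2.2. We first put a relation into an algebraic family.

**2.1.2. Lemma.** *Suppose that the members of $B$ with a quadratic relation of rank $r$ do not lie in a countable union of proper subvarieties. Then there are $c_1,\dots,c_r\in\mathbb Q^\times$ and a smooth irreducible locally closed $Y\subset M$, étale over the smooth locus of $B$, such that $\sum c_i\ell_{x_i}^2=0$ at every point of $Y$ and the very general point of $Y$ is free. In particular the very general member of $B$ has a relation of rank $r$.*

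*Proof.* For each $c=(c_i)$, the equation $\sum c_i\ell_{x_i}^2=0$ defines a countable union of closed subvarieties of $M|_B$, as does any rational equivalence in a family [14]. There are countably many $c$. Hence one of these subvarieties, say $R$, is irreducible, dominates $B$ and contains a free point. A very general point of $R$ is free, and $R\to B$ is smooth there. Cut $R$ with general hyperplanes through such a point and pass to an open subset to obtain $Y$. The non-free points of $Y$ map into a countable union of proper subvarieties of $B$, which gives the last assertion. ∎

### 2.2. Fixing two rows of the period matrix

Let $Y$ be as in 2.1.2. We have to prove that $n\le 2g-1+r$.

Write the points of $X$ as $(\tau,z_1,\dots,z_r)$, with $z_i=(z_{i1},\dots,z_{ig})$. The first two rows of the symmetric matrix $\tau$ have $2g-1$ independent entries, and they define a map $P:X\to\mathbb C^{2g-1}$. Set
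$$\Phi=\big(P;\ z_{11},z_{12},\dots,z_{r1},z_{r2}\big):X\longrightarrow\mathbb C^{2g-1}\times\mathbb C^{2r}.$$
Let $\tilde Y\subset X$ be a lift of any small connected open subset of $Y$.

**2.2.1. Proposition.** *The generic rank of $\Phi|_{\tilde Y}$ is $\min(n,\,2g-1+2r)$.*

We postpone the proof to 2.3.

*Proof of 2.1.1.* By Vandermonde there are rational numbers $e_0,\dots,e_g$ with $\sum_\nu e_\nu\nu^j=\delta_{j2}$ for $0\le j\le g$. By (1), at every point of $Y$ we have
$$\sum_{i,\nu}c_ie_\nu\{\nu x_i\}=0 .$$
Replace $Y$ by the open set which 1.2.1 attaches to this cycle. Take a point of $\tilde Y$ where both $P$ and $\Phi$ have their generic rank, and let $\Sigma$ be the germ of the fibre of $P|_{\tilde Y}$ through it.

The abelian scheme over $\Sigma$ is the quotient of $\Sigma\times\mathbb C^g$ by the translations $\zeta\mapsto\zeta+a+\tau b$, with $a,b\in\mathbb Z^g$. The first two rows of $\tau$ are constant on $\Sigma$, so $\omega=d\zeta_1\wedge d\zeta_2$ descends to the total space. Its pull-back by the section $\nu x_i$ is $\nu^2dz_{i1}\wedge dz_{i2}$. Lemma 1.2.1 gives
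$$\sum_{i=1}^r c_i\,dz_{i1}\wedge dz_{i2}=0\quad\text{on }\Sigma .$$
The left side is a symplectic form on $\mathbb C^{2r}$. The image in $\mathbb C^{2r}$ of the tangent space to $\Sigma$ is therefore isotropic, of dimension at most $r$. This tangent space is the kernel of $d(P|_{\tilde Y})$, so $\Phi|_{\tilde Y}$ has rank at most $2g-1+r$. Since $r\ge1$, Proposition 2.2.1 forces $n\le2g-1+r$. ∎

### 2.3. The proof of 2.2.1

The argument is modelled on Gao's application of (2) to the Betti map [7].

Let $d$ be the generic rank, and suppose that $d<n$. Choose a free point of $\tilde Y$, lying over a Hodge generic point, at which the rank is $d$. The fibre $Z$ of $\Phi|_{\tilde Y}$ through it is a smooth germ of dimension $n-d>0$. Its image in $\mathbb A_g$ has positive dimension because $Y\to B$ is quasi-finite. By the Fact in 1.3, $W=M$.

Now $Z$ lies in a fibre of $\Phi$, which is a linear section of $X$ of codimension $2g-1+2r$. Also $u(Z)\subset Y$. Thus (2) gives
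$$\dim M-(2g-1+2r)+n\ \ge\ (n-d)+\dim M,$$
that is, $d\ge 2g-1+2r$. ∎

## 3. Orbits on Jacobians.

### 3.1. Torsion divisors supported on $g$ points

We shall use Raynaud's theorem [12]: an irreducible subvariety of an abelian variety in which the torsion points are Zariski dense is a translate of an abelian subvariety.

**3.1.1. Lemma.** *Let $C$ be any smooth projective curve of genus $g\ge3$, and let $a_1,\dots,a_g$ be nonzero integers with sum zero. There are points $p_1,\dots,p_g\in C$ such that $\sum a_ip_i$ is torsion in $J=J(C)$, while no $p_i-p_j$ with $i\neq j$ is torsion.*

*Proof.* The map $C^g\to J$, $(p_i)\mapsto\sum a_ip_i$, is generically étale, because $g$ general points impose independent conditions on $H^0(K_C)$. Hence the preimage of the torsion subgroup is Zariski dense in $C^g$.

The surface $C-C$ contains $0$ and generates $J$, so it is not a translate of an abelian subvariety. Its torsion points therefore lie in a proper closed subset. Consequently the tuples with some $p_i-p_j$ torsion lie in a proper closed subset of $C^g$. ∎

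Take $(a_i)=(1,\dots,1,1-g)$ and put $x_i=p_i-p_g$. A torsion divisor vanishes in $CH_0(C)$. Pushing it forward to $J$ we get
$$\{x_1\}+\dots+\{x_{g-1}\}=(g-1)\{0\},\qquad x_i\text{ non-torsion}. \tag{3}$$
By (1) and Newton's identities, the elementary symmetric functions of the $\ell_{x_i}$ vanish, so $\ell_{x_i}^{\,g-1}=0$. In particular every Jacobian of genus $3$ carries a non-torsion element of $\operatorname{Pic}^0$ with square zero.

### 3.2. The orbit of $k\{0\}$

**3.2.1. Theorem.** *Let $J$ be the Jacobian of a very general curve of genus $g\ge3$. Then $\rho(J)=g-2$. The orbit $|k\{0\}|$ consists of cycles supported on torsion points if and only if $k\le g-2$.*

*Proof.* On any abelian variety $A$, suppose that $\sum_{i=1}^k\{x_i\}=k\{0\}$ and that some $x_i$ is not torsion. By (1), $\sum x_i=0$ in $A_{\mathbb Q}$ and $\mu(\sum x_i^2)=0$. The span of the $x_i$ is nonzero and has dimension at most $k-1$. By the last remark of 1.1,
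$$\rho(A)\le k-1. \tag{4}$$
Thus (3) gives $\rho(J)\le g-2$.

The Jacobian locus has dimension $3g-3$, and it is Hodge generic since its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$. Theorem 2.1.1 gives $\rho(J)\ge g-2$. Now (4) excludes non-torsion points for $k\le g-2$.

Finally, subtract from $x_1$ in (3) the torsion point $\sum x_i$. This does not change its class with rational coefficients, and it makes the sum of the points zero. By Roitman's theorem [13] the Albanese kernel is torsion free, so (3) now holds integrally. Adding copies of $\{0\}$ covers every $k\ge g-1$. ∎

**3.2.2. Corollary.** *On a very general polarized abelian variety $A$ of dimension $g$ we have $\rho(A)\ge(g-1)(g-2)/2$. The cycles in $|k\{0\}|$ are supported on torsion points for all $k\le(g-1)(g-2)/2$.*

*Proof.* After an isogeny the polarization is principal. Apply 2.1.1 with $n=g(g+1)/2$, and then (4). ∎

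In degree two we can describe all the orbits.

**3.2.3. Corollary.** *Let $A$ be a very general abelian variety of dimension at least $4$, or a very general Jacobian of genus at least $5$. If $\{a\}+\{b\}=\{c\}+\{d\}$ in $CH_0(A)$, then the two unordered pairs agree modulo torsion. Both bounds are optimal.*

*Proof.* By (1), $a+b=c+d$ in $A_{\mathbb Q}$, and $\mu$ kills
$$a^2+b^2-c^2-d^2=2(a-c)(a-d).$$
This element has rank at most $2$, and $\rho(A)\ge3$. So it is zero, and $a=c$ or $a=d$ in $A_{\mathbb Q}$. The statement fails in dimension $3$ by (3). It fails for Jacobians of genus $4$ by 3.1.1 with weights $(1,1,-1,-1)$. ∎

## 4. Relations of least rank in dimensions 4, 5 and 6.

### 4.1. The relation between two fibres of a cover

By a Prym variety we mean that of an étale double cover.

**4.1.1. Theorem.** *A very general abelian variety of dimension $3,4,5,6$ has $\rho=1,3,6,10$ respectively. A very general Prym variety of dimension $g\ge5$ has $\rho=g+1$.*

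Dimension $3$ is contained in 3.2.1. The Prym map is dominant for $g\le5$ and generically finite onto its image for $g\ge5$, and the closure of its image contains the Jacobians [2], [6]. For $g\ge5$ the Prym locus is thus Hodge generic of dimension $3g$. So all the lower bounds follow from 2.1.1. By 2.1.2 it remains to produce relations of the stated ranks at the very general points of a small analytic open set of moduli. One construction serves in all cases.

Let $G$ be a finite group and $L$ a rational representation with $L^G=0$. Fix an invariant lattice $L_{\mathbb Z}$ and an invariant positive definite form $\langle\,,\rangle$, extended bilinearly to $L_{\mathbb C}$. Let $f:T\to\mathbb P^1$ be a connected Galois cover with group $G$, whose branch points in $\mathbb C^\times$ are $b_1,\dots,b_m$, with $m\ge2$. We assume that the inertia groups over the $b_j$ have order two and act on $L$ by reflections. The ramification over $0$ and $\infty$ is arbitrary.

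Choose points $t_0,t_\infty$ over $0,\infty$, with stabilizers $I_0,I_\infty$, and set
$$r=\dim L^{I_0}+\dim L^{I_\infty}.$$
Let $A(f)$ be the identity component of $(J(T)\otimes L_{\mathbb Z})^G$, and let $g$ be its dimension. Its holomorphic $1$-forms are the invariant $L_{\mathbb C}$-valued holomorphic $1$-forms on $T$. The Euler characteristic of the sheaf $(f_*\mathbb Q\otimes L)^G$ is $r-m$, and its only cohomology is in degree one. Hence
$$m=2g+r .$$
Moving $b=(b_1,\dots,b_m)$ in a small polydisc $\Delta$ gives a family of covers $f_b$. Scaling $b$ does not change $A(f_b)$, so the period map has rank at most $m-1=2g-1+r$.

**4.1.2. Proposition.** *Assume that $r>0$ and that the period map has rank $m-1$ on $\Delta$. Then $A(f_b)$ has a quadratic relation of rank $r$ for all $b$ outside a countable union of proper analytic subsets of $\Delta$.*

The proof is given in 4.4.

### 4.2. Sixfolds

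Take $G=W(E_6)$ and let $L$ be its reflection representation. Consider covers with $24$ branch points, all with a reflection as local monodromy. Then $A(f)$ is isogenous to Kanev's Prym–Tyurin variety, which has dimension $6$. The main theorem of [1] says that the resulting map from the $21$-dimensional Hurwitz space to the moduli space of principally polarized sixfolds is dominant.

Place two branch points of a general such cover at $0$ and $\infty$. Then $m=22$, $r=5+5$, and the period map has rank $21$. Proposition 4.1.2 gives a relation of rank $10$.

### 4.3. Prym varieties

Put $r=3$ if $g=4$, and $r=g+1$ if $g\ge5$. Let $\mathcal E$ be the moduli space of the following data: an étale double cover $\tilde C\to C$ with $C$ of genus $g+1$, distinct points $p_1,\dots,p_r\in C$ with sum $D$, and a form $\varphi\in H^0(K_C+D)$. After adding a level structure we may take $\mathcal E$ smooth and irreducible.

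Call a point of $\mathcal E$ *good* if:

1. $h^0(K_C-D)=g+1-r$, and $\varphi$ has nonzero residues and simple zeros;
2. the differential of the Prym map is injective on the annihilator $N_\varphi\subset H^1(T_C)$ of $\varphi\cdot H^0(K_C-D)\subset H^0(2K_C)$.

Under (1) we have $\dim N_\varphi=2g-1+r$.

**4.3.1. Lemma.** *The good points form a nonempty Zariski open subset of $\mathcal E$.*

*Proof.* Both conditions are open, and the first holds generically. For $g\ge5$ the second follows from the generic finiteness of the Prym map.

Let $g=4$. For a general double cover, the differential of the Prym map has a two-dimensional kernel, with basis $\xi_1,\xi_2$. By Noether's theorem the quadratic forms $Q_i(\varphi)=\xi_i(\varphi^2)$ on $H^0(K_C)$ are linearly independent. Therefore $dQ_1\wedge dQ_2\ne0$: otherwise contraction with the Euler field would give $Q_1dQ_2=Q_2dQ_1$, and $Q_1/Q_2$ would be constant.

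So there is a holomorphic $\varphi$ for which the two linear forms $\omega\mapsto\xi_i(\varphi\omega)$ are independent. Their common kernel has dimension $3$, and it meets $H^0(K_C-D)$ trivially when $D$ consists of three general points. The two forms remain independent on $H^0(K_C-D)$, which is the second condition. It then holds at a general point of $\mathcal E$. ∎

**4.3.2. Lemma.** *The points at which all periods of $\varphi$ on $C\setminus D$ lie in $2\pi i\mathbb Q$ are Zariski dense in $\mathcal E$.*

*Proof.* The class of $\varphi$ defines locally a holomorphic map from $\mathcal E$ to $H^1(C\setminus D,\mathbb C)$. The image of its differential contains $F^1=H^0(K_C+D)$. Modulo $F^1$, the differential is the cup product with $\varphi$,
$$H^1(T_C(-D))\to H^1(\mathcal O_C).$$
This is onto for $\varphi\neq0$, since the map of sheaves has finite cokernel. Our map is thus a submersion wherever $\varphi\ne0$.

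Nonzero forms with purely imaginary periods exist, with any prescribed nonzero real residues of sum zero. Near such a form, the locus of imaginary periods is $\mathbb R^a\times\mathbb C^{a'}\subset\mathbb C^{a+a'}$ in suitable coordinates, so it lies in no proper analytic subset. The points of the statement are dense in this locus. ∎

Choose a good point with periods in $2\pi i\mathbb Q$. After multiplying $\varphi$ by an integer we have $\varphi=dv/v$, where $v:C\to\mathbb P^1$ has its zeros and poles exactly on $D$. Away from $D$ the map $v$ has $m=2g+r$ simple critical points $c_1,\dots,c_m$.

Deform $v$, keeping its ramification over $0$ and $\infty$. The $m$ critical values $b_j$ are coordinates on the space of such deformations. The Kodaira–Spencer class of $\partial/\partial b_j$ is, up to a nonzero scalar, evaluation at $c_j$ on $H^0(2K_C)$. These classes span the annihilator of
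$$H^0\Big(2K_C-\sum c_j\Big)=\varphi\cdot H^0(K_C-D),$$
which is $N_\varphi$. So the period map of the Prym varieties has rank $m-1$. This persists nearby, and we may assume that the $b_j$ are distinct.

Let $f:T\to\mathbb P^1$ be the Galois closure of $\tilde C\to\mathbb P^1$. Let $L$ be the part of the permutation representation on a fibre of $\tilde C$ which is anti-invariant under the covering involution $\sigma$. Then $L^G=0$, and $A(f)$ is isogenous to the Prym variety. The inertia over $b_j$ acts on the fibre as $(p\ q)(\sigma p\ \sigma q)$. It exchanges the basis vectors $p-\sigma p$ and $q-\sigma q$ of $L$ and fixes the others, so it is a reflection.

Proposition 4.1.2 now gives a relation of rank $r$. This covers Prym varieties, and hence dimensions $4$ and $5$.

### 4.4. Moving a branch point and the proof of 4.1.2

Write $A=A(f)$. For $t\in T$ and $\lambda\in L$, the $L$-valued divisor $\sum_{\gamma\in G}\gamma t\otimes\gamma\lambda$ has degree zero, because $L^G=0$. It defines an element $x(t,\lambda)\in A_{\mathbb Q}$, linear in $\lambda$, with $x(\gamma t,\gamma\lambda)=x(t,\lambda)$. For $\lambda\in L_{\mathbb Z}$ sufficiently divisible, $x(\cdot,\lambda)$ comes from a morphism $T\to A$.

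Given an orthogonal basis $(\lambda_i)$ of $L$, put
$$q(t)=\sum_i\frac{x(t,\lambda_i)^2}{\langle\lambda_i,\lambda_i\rangle}\in\operatorname{Sym}^2A_{\mathbb Q}.$$
This does not depend on the basis, so $q(\gamma t)=q(t)$. Push the principal divisor $f^*0-f^*\infty$ forward by each $x(\cdot,\lambda_i)$, apply (1) with $j=2$, and add with the weights $1/\langle\lambda_i,\lambda_i\rangle$. The result is
$$|G|\ \mu\big(q(t_0)-q(t_\infty)\big)=0 .$$
The map $x(t_0,\cdot)$ is $I_0$-invariant, so it kills the orthogonal complement of $L^{I_0}$. The same holds at $\infty$. Hence $q(t_0)-q(t_\infty)$ has rank exactly $r$, provided that
$$L^{I_0}\oplus L^{I_\infty}\to A_{\mathbb Q},\qquad(\lambda,\lambda')\mapsto x(t_0,\lambda)+x(t_\infty,\lambda')$$
is injective. We prove this for very general $b$, by a computation of the kind introduced by Rauch [11].

Suppose not. There are countably many pairs $(\lambda,\lambda')$, so for some nonzero integral pair the divisor
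$$E=\sum_\gamma\gamma t_0\otimes\gamma\lambda+\sum_\gamma\gamma t_\infty\otimes\gamma\lambda'$$
is principal for every $b\in\Delta$. After shrinking $\Delta$, it is the divisor of a meromorphic map $h$ from the total space of the covers to the torus $\mathbb C^\times\otimes L_{\mathbb Z}$. On a fibre $T$, the form $\psi=d\log h$ is $G$-invariant and $L_{\mathbb C}$-valued, with at most simple poles, all over $0$ and $\infty$. Its residues at $t_0$ and $t_\infty$ are $|I_0|\lambda$ and $|I_\infty|\lambda'$, so $\psi\neq0$.

Fix $j$, and lift $\partial/\partial b_j$ to the total space keeping $f$ and the other $b_i$ constant. This vector field is holomorphic away from the points $p$ over $b_j$, and it is tangent to the support of $E$. Near such a point $p$ write $f=b_j+z^2$. The field is then
$$\frac{\partial}{\partial b_j}-\frac1{2z}\frac{\partial}{\partial z}. \tag{5}$$
Applying it to $\log h$ gives a meromorphic $L_{\mathbb C}$-valued function $F$ on $T$. Its only poles lie over $b_j$, with principal parts $-\psi(p)/2z$, where we evaluate forms using $dz$.

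Let $\omega$ be an invariant $L_{\mathbb C}$-valued holomorphic form. The residue theorem for $\langle F,\omega\rangle$ gives
$$\sum_{f(p)=b_j}\langle\psi(p),\omega(p)\rangle=0 .$$
The terms are all equal by $G$-invariance, so each is zero. The inertia at $p$ sends $z$ to $-z$. Hence $\psi(p)$ and $\omega(p)$ both lie on the $(-1)$-eigenline of a reflection, and the form $\langle\,,\rangle$ is nondegenerate on that line.

We can choose $\omega$ with $\omega(p)\ne0$. Indeed, the polar parts of (5) represent the Kodaira–Spencer class of $\partial/\partial b_j$. If every invariant $\omega$ vanished over $b_j$, this vector would lie in the kernel of the differential of the period map. But by hypothesis that kernel is the line spanned by $\sum b_i\,\partial/\partial b_i$.

It follows that $\psi$ vanishes at all the points over $b_1,\dots,b_m$. These are exactly the zeros of $df/f$, and they are simple. So $\psi/(df/f)$ is holomorphic on $T$, hence constant. It is also $G$-invariant, and $L^G=0$. Thus $\psi=0$, a contradiction. This proves 4.1.2, and with it 4.1.1. ∎

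## 5. A cube vanishes on every abelian fourfold.

### 5.1. Anti-invariant torsion divisors

By 4.1.1, a product of two non-torsion elements of $\operatorname{Pic}^0$ is never zero on a very general fourfold. For products of three elements the situation is different. We argue as in 3.1, with the two dimensions of a fibre of the Prym map taking the place of two of the points.

**5.1.1. Theorem.** *Every complex abelian fourfold $A$ has a non-torsion $D\in\operatorname{Pic}^0(A)$ with $D^3=0$ in $CH^3(A)$.*

*Proof.* The statement is invariant under isogeny, so it suffices to find a non-torsion $x\in A$ with $\ell_x^3=0$. If $A$ is not simple, take $x$ in an abelian subvariety of dimension $1$ or $2$.

Let $A$ be simple. Isogeny classes are dense in moduli, and the Prym map in genus $5$ is dominant, with fibres of dimension at least $2$. We may therefore assume that $A$ is the Prym variety of a family of double covers $\tilde C_s\to C_s$, with $C_s$ non-hyperelliptic of genus $5$. Here $s$ runs over a smooth irreducible surface $S$, quasi-finite over the moduli space of double covers. Let $\mathcal C\to S$ be the family of the $\tilde C_s$, and define
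$$\alpha:\mathcal C\to A,\qquad\alpha(p)=2(p-\sigma p).$$
Then $\alpha\circ\sigma=-\alpha$. On each fibre $\alpha$ is, up to translation, twice the Abel–Prym map, and the latter is an embedding [4, §12.5].

Thus $\tilde C_s$ is isomorphic to a component of the preimage of $\Gamma_s=\alpha(\tilde C_s)$ under multiplication by $2$. It has finitely many involutions, so each $\Gamma_s$ arises from only finitely many $s$. The closure $V$ of $\alpha(\mathcal C)$ therefore has dimension $2$ or $3$. We claim that for some integer $n\ge2$ the map of fourfolds
$$\delta_n:\mathcal C\times_S\mathcal C\to A,\qquad(p,q)\mapsto\alpha(q)-n\alpha(p)$$
is dominant.

Suppose first that $\dim V=3$. At a fixed $(p,q)$ the Jacobian determinant of $\delta_n$ is a polynomial in $n$. The coefficient of $n^3$ is nonzero if $d\alpha_p$ has rank $3$ and its image does not contain the tangent vector to $\Gamma_s$ given by $q$. This holds for general $p$ and $q$, because $\Gamma_s$ generates $A$. So the claim is true for large $n$.

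Suppose now that $\dim V=2$. Infinitely many curves $\Gamma_s$ pass through a general point of $V$, so the pairs $(\alpha(p),\alpha(q))$ are dense in $V\times V$. It suffices to show that two general tangent planes of $V$, translated to the origin, are complementary. Otherwise they give a family of pairwise incident lines in $\mathbb P^3$, and such lines are coplanar or concurrent. In the first case a nonzero holomorphic $1$-form of $A$ vanishes on $V$. In the second, $V$ is stable under a one-parameter subgroup, and hence under its Zariski closure. Both contradict the simplicity of $A$. This proves the claim.

The pairs $(p,q)$ with $\delta_n(p,q)$ torsion are therefore Zariski dense in $\mathcal C\times_S\mathcal C$. By Raynaud's theorem the torsion points are not dense in $V$, so we can choose such a pair with $x=\alpha(p)$ non-torsion. Then $\alpha(q)=nx$ in $A_{\mathbb Q}$, and the divisor $q-\sigma q-n(p-\sigma p)$ is torsion on $\tilde C_s$. Its push-forward by $\alpha$ gives
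$$\{nx\}-\{-nx\}-n\{x\}+n\{-x\}=0\quad\text{in }CH_0(A).$$
By (1) with $j=3$ we obtain $2(n^3-n)\,\ell_x^3=0$. ∎
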